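# The Sharp Regularity Threshold for the Admissible Harmonic Elastic Wave System

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider three-dimensional elastic waves in admissible harmonic materials. An, Chen and Yu controlled the solution for a short time when the divergence part of the data is in $H^{3+}$ and the curl part is in $H^{4+}$. We prove local well-posedness with these parts in $H^s$ and $H^\sigma$, where $3<s<7/2$ and $\sigma\ge s$, whenever $s>\frac52+\frac2\sigma$. For an explicit isotropic nonlinearity we prove norm inflation whenever $s<\frac52+\frac2\sigma$. In particular, the curl part needs no extra regularity once $s>\frac{5+\sqrt{57}}4\approx3.137$, and this exponent cannot be lowered. The positive result combines a transversality estimate for the two waves with a local comparison to more regular solutions. The counterexample uses the slower wave as a waveguide for the faster one.

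## 1. Introduction

The displacement $U:\mathbb R^{1+3}\to\mathbb R^3$ of an *admissible harmonic* elastic material, in the sense of An–Chen–Yu [3], solves
$$\partial_t^2U-c_2^2\Delta U-(c_1^2-c_2^2)\nabla\operatorname{div}U=\nabla\big(G(\partial U)\big).\tag{1.1}$$
Here $c_1>c_2>0$, and $G$ is a smooth scalar function of the matrix $(\partial_jU^k)$. The equation in [3] also displays the divergence of a cofactor matrix, which vanishes identically. We rescale time so that $c_2=1$.

Write $U=\phi+\psi$, where the *divergence part* $\phi$ is curl free and the *curl part* $\psi$ is divergence free. The region of hyperbolicity $\mathcal R$ consists of the matrices $M$ with
$$(c_1^2-1)|\xi|^2+\frac{\partial G}{\partial M_{jk}}(M)\,\xi_j\xi_k>0\qquad\text{for all }\xi\ne0.$$
In this region $\phi$ is the faster wave and $\psi$ the slower one. Since $\partial U$ will be continuous and vanish at infinity, we assume $0\in\mathcal R$ and replace $\mathcal R$ by its component containing $0$. We write $U[t]=(U,\partial_tU)(t)$ and
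$$\|U[t]\|_{s,\sigma}=\|\phi[t]\|_{H^s\times H^{s-1}}+\|\psi[t]\|_{H^\sigma\times H^{\sigma-1}}.$$

The main theorem of [3] bounds the lifespan from below, and the solution from above, in terms of $\|U[0]\|_{s,s+1}$ for $3<s<7/2$. We determine how much of the extra derivative on $\psi$ is needed.

### 1.1. Main Results

**Theorem 1.1 (Main theorem).** *Let $3<s<7/2$, $\sigma\ge s$, and*
$$s>\frac52+\frac2\sigma.\tag{1.2}$$
*For every $D>0$ and compact $K\subset\mathcal R$ there are $T,C>0$ with the following property. If $\|U[0]\|_{s,\sigma}\le D$ and $\partial U(0,\cdot)$ takes values in $K$, then (1.1) has a solution on $[0,T]$ such that $\partial U$ stays in a compact subset of $\mathcal R$ and*
$$\sup_{t\in[0,T]}\|U[t]\|_{s,\sigma}+\|\partial_{t,x}^2\phi\|_{L^2_tL^\infty_x}+\|\partial_{t,x}^2\psi\|_{L^2_tL^\infty_x}\le C.\tag{1.3}$$
*It is unique among solutions with these two properties for some $C$, and it is smooth if the data are smooth. The solutions for two such data satisfy*
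$$\sup_{t\in[0,T]}\|(U-U')[t]\|_{1,2}\le C\|(U-U')[0]\|_{1,2}.\tag{1.4}$$

**Theorem 1.2 (Sharpness).** *Let $G(\partial U)=(\operatorname{div}U)^2+|\operatorname{curl}U|^2\operatorname{div}U$. Suppose that $3<s\le\sigma$ and $s<\frac52+\frac2\sigma$. For every $\delta\in(0,1)$ there are Schwartz data with $\|U[0]\|_{s,\sigma}\le\delta$ for which no solution $U[\cdot]\in L^\infty([0,\delta];H^s\times H^{s-1})$ of (1.1) satisfies*
$$\sup_{0\le t\le\delta}\|\phi(t)\|_{H^s}\le\delta^{-1}.$$

Taking $\sigma=s$ gives a statement that does not involve the decomposition.

**Corollary 1.3.** *Let $s_*=\frac{5+\sqrt{57}}4$. For $s_*<s<7/2$ and every $G$, the system (1.1) is locally well-posed in $H^s\times H^{s-1}$ in the sense of Theorem 1.1. For $3<s<s_*$ this fails for some $G$.*

**Remark 1.4.** Theorem 1.1 of [3] is the case $\sigma=s+1$; its additional bound on $\partial^3_{t,x}\psi$ is the Strichartz estimate for free waves. Condition (1.2) allows some $\sigma<4$ for every $s\in(3,7/2)$, and it removes the whole extra derivative for $s>s_*$. Theorem 1.2 shows that $\sigma$ must nevertheless approach $4$ as $s\downarrow3$.

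**Remark 1.5.** The proof of Theorem 1.1 uses the result of [3], restated below as Theorem 3.2. The proof of Theorem 1.2 does not. We leave open the curve $s=\frac52+\frac2\sigma$. We also do not treat the variant in [3] in which $\psi$ solves a quasilinear equation.

### 1.2. History of Previous Low-Regularity Results

Consider first a scalar wave equation in three dimensions whose metric depends on the gradient of the unknown. Energy methods give local well-posedness for $s>7/2$ [10]. Strichartz estimates lowered the exponent in work of Bahouri–Chemin [5], Tataru [18] and Klainerman–Rodnianski [12]. Smith–Tataru [17] reached $s>3$, and Wang [19] gave a geometric proof. Lindblad's examples [13] show that this is optimal.

For the compressible Euler equations, rough sound waves coupled to vorticity were treated by Disconzi–Luo–Mazzone–Speck [9], Wang [20] and Andersson–Zhang [4]. For elastic waves, An–Chen–Yin [2] proved ill-posedness in $H^3$. To our knowledge, [3] is the best previous positive result for (1.1) without symmetry, and no ill-posedness above $H^3$ was known.

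The exponent in (1.2) has a linear counterpart. For metrics with $\sigma-2$ derivatives in $L^1_tL^\infty_x$, Tataru's Strichartz estimates [18] lose $\frac2\sigma-\frac12$ derivatives near the $L^2_tL^\infty_x$ endpoint. The waveguide examples of Smith–Sogge [15] and Smith–Tataru [16] show that such losses occur. Neither result applies directly here. Our metric also depends on the rougher faster wave, and a counterexample must come from a solution of the nonlinear system.

### 1.3. Proof Strategy and New Difficulties

**Energy estimates.** The equation for $\phi$ loses a derivative of $\psi$. We use instead a pressure $p$, which solves a wave equation with no such loss.

**Strichartz estimates.** For a fast wave of frequency $\lambda$, we truncate $\psi$ at frequency $\lambda^{2/\sigma}$. On small space-time cylinders we compare $U$ with an exact solution to which [3] applies. Summing lossless estimates over short intervals goes back to [5, 18]. Using a sharp nonlinear theorem on each interval is an idea of Ai–Ifrim–Tataru [1], also used in [4].

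**Concentration of the slower wave.** The comparison is valid only on cylinders carrying little energy of $\psi$, so cylinders of a single size would lose too much. We let the size depend on the local energy. The resulting sum is controlled by an interaction estimate, which says that the faster wave cannot stay near the energy of the slower one. Its proof is in the spirit of the bilinear virial identities of Planchon–Vega [14].

**Norm inflation.** A plane moving at the faster speed is spacelike for the slower wave, so we can prescribe $\psi$ on it. This lets us build a waveguide like those of [15, 16]. We modulate the guide in time so that it repeatedly undoes diffraction. A narrow beam then steepens according to Burgers' equation, as a plane wave would.

### 1.4. Paper Outline

Sections 2 and 3 contain the equations and preliminary estimates. Section 4 gives the bootstrap assumptions and the energy estimates. Section 5 reduces Theorem 1.1 to two propositions, which are proved in Sections 6 and 7. Section 8 proves Theorem 1.2.

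### 1.5. Notations

- $\partial$ denotes spatial derivatives, $\boldsymbol\partial$ space-time derivatives, and $\Box=\partial_t^2-\Delta$.
- Repeated indices are summed, $B:M=B^{jk}M_{jk}$, and $(xM)^k=x^jM_{jk}$.
- $L^qL^r$ means $L^q_tL^r_x$. The ball of radius $\rho$ about the origin is $B_\rho$.
- $P_\nu$, $\nu=1,2,4,\dots$, is an inhomogeneous Littlewood–Paley decomposition in $x$. The smooth cutoff to frequencies $\lesssim\mu$ is $P_{\le\mu}$, and $P_{>\mu}=1-P_{\le\mu}$.
- Smooth data and solutions belong to $H^k$ for every $k$.

## 2. PDEs under Study

Set
$$H(M)=(c_1^2-1)\operatorname{tr}M+G(M)-G(0),\qquad B^{jk}=\frac{\partial H}{\partial M_{jk}},\qquad g^{jk}=\delta^{jk}+\tfrac12(B^{jk}+B^{kj}).$$
On compact subsets of $\mathcal R$ we have $g\ge(1+c)I$ for some $c>0$. For a solution $U$ define
$$V=\partial U,\qquad p=H(V),\qquad\omega=\operatorname{curl}U,\qquad L_V=\partial_t^2-g^{jk}(V)\partial_j\partial_k.$$
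Then (1.1) reads $\Box U=\nabla p$.

**Proposition 2.1.** *Solutions of (1.1) satisfy*
$$\Box\psi=0,\qquad L_V\phi^i=B^{jk}(V)\partial_i\partial_j\psi^k,\tag{2.1}$$
$$\Box V=\partial^2p,\qquad L_Vp=Q(V):=H''(V)[\partial_tV,\partial_tV]-H''(V)[\partial_iV,\partial_iV].\tag{2.2}$$

*Proof.* The Helmholtz projections give $\Box\psi=0$ and $\Box\phi^i=B^{jk}\partial_i\partial_j(\phi^k+\psi^k)$. Since $\partial_i\phi^k=\partial_k\phi^i$, this is (2.1). Differentiating (1.1) gives $\Box V_{jk}=\partial_j\partial_kp$. The chain rule then gives $\Box p=B^{jk}\partial_j\partial_kp+Q(V)$. ∎

Smooth data with $V(0)$ in a compact subset of $\mathcal R$ have a local smooth solution. Indeed, solve (2.1) by the classical theory [10]. Then $\Omega=\operatorname{curl}\phi$ satisfies $L_V\Omega=O(|\partial V||\partial\Omega|)$, so it remains zero. By the usual continuation criterion, the solution stays smooth while $V$ remains in a compact subset of $\mathcal R$ and $\boldsymbol\partial V\in L^1L^\infty$. Under those two conditions we have the energy inequality
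$$\|\boldsymbol\partial w(t)\|_{L^2}\lesssim\|\boldsymbol\partial w(t')\|_{L^2}+\Big|\int_{t'}^t\|L_Vw\|_{L^2}\Big|.\tag{2.3}$$

## 3. Preliminary Estimates

### 3.1. Product and Elliptic Estimates

If $V$ is bounded in $H^2$, smooth functions of $V$ are bounded multipliers on $H^a$ for $0\le a\le2$. For $a>0$ we use the standard paraproduct bounds (see [6, Chapter 2])
$$\|ff'\|_{H^a}\lesssim\|f\|_{L^\infty}\|f'\|_{H^a}+\|f'\|_{L^\infty}\|f\|_{H^a},\tag{3.1}$$
$$\big\|\nu^a\|[P_\nu,b]\partial f\|_{L^2}\big\|_{\ell^2_\nu}\lesssim\|\partial b\|_{L^\infty}\|f\|_{H^a}+\|f\|_{L^\infty}\|\partial b\|_{H^a}.\tag{3.2}$$

**Lemma 3.1.** *Let $K\subset\mathcal R$ be compact and let $Z$ be a smooth vector field.*

*(i) For $M\in K$ and $1<r<\infty$,*
$$\|\partial Z\|_{L^r(B_\rho)}\lesssim\|(B(M):\partial Z,\ \operatorname{curl}Z,\ Z)\|_{L^r(B_{\rho+1})}.$$

*(ii) Let $V:\mathbb R^3\to K$ with $\|V\|_{H^2}\lesssim1$. If $Y=C^\varepsilon$ with $0<\varepsilon<\frac12$, or $Y=H^a$ with $1<a<\frac32$, then*
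$$\|\partial Z\|_Y\lesssim\|B(V):\partial Z\|_Y+\|\operatorname{curl}Z\|_Y+\|Z\|_{H^2}.$$

*Proof.* For constant $B=B(M)$,
$$(B^{jk}\xi_j\xi_k)\hat Z^i=\xi_iB^{jk}\xi_j\hat Z^k+B^{jk}\xi_j(\xi_k\hat Z^i-\xi_i\hat Z^k).$$
Thus Calderón–Zygmund operators recover $\partial Z$ from $B:\partial Z$ and $\operatorname{curl}Z$. A cutoff gives (i).

In (ii), $B(V)$ is bounded in $C^{1/2}$. Freezing coefficients on small balls gives the $C^\varepsilon$ estimate. It also gives the $L^2$ estimate with lower-order term $\|Z\|_{L^2}$. Apply the latter to $\langle\partial\rangle^aZ$. With $b=B(V)-B(0)$, the Kato–Ponce inequality [11] bounds the commutator by
$$\|\partial b\|_{L^6}\|\langle\partial\rangle^{a-1}\partial Z\|_{L^3}+\|\langle\partial\rangle^ab\|_{L^3}\|\partial Z\|_{L^6}\lesssim\|Z\|_{H^2}.\qquad∎$$

### 3.2. The Estimates of An, Chen and Yu

**Theorem 3.2 ([3]).** *Let $3<N<7/2$ and $D_0>0$, and let $K_0\subset\mathcal R$ be compact. There is $T_0\in(0,1]$ such that smooth data with $\|\tilde U[0]\|_{N,N+1}\le D_0$ and $\partial\tilde U(0)\in K_0$ have a smooth solution on $[0,T_0]$. The gradient $\tilde V=\partial\tilde U$ stays in a fixed compact subset of $\mathcal R$, and*
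$$\sup_t\|\tilde U[t]\|_{N,N+1}+\|\boldsymbol\partial\tilde V\|_{L^2L^\infty}\lesssim1.$$
*Let $\Box_{\tilde{\mathbf g}}$ be the Laplace–Beltrami operator of the metric with inverse $-\partial_t\otimes\partial_t+g^{jk}(\tilde V)\partial_j\otimes\partial_k$. Solutions of $\Box_{\tilde{\mathbf g}}w=0$ satisfy*
$$\|P_\nu\boldsymbol\partial w\|_{L^2L^\infty}\lesssim\nu^{N-2}\|\boldsymbol\partial w(0)\|_{L^2}.\tag{3.3}$$
*The constants depend only on $N,D_0,K_0$ and the equation.*

The first part is the main theorem of [3]. Estimate (3.3) is the frequency-localized Strichartz estimate [3, Theorem 8.2], summed over the partition in [3, Section 8.1]. In detail, put $\varepsilon_0=(N-3)/10$. There are $O(\nu^{8\varepsilon_0})$ intervals, and the constant on each is $O(\nu^{1+\varepsilon_0})$. The energy inequality then gives the total $\nu^{1+5\varepsilon_0}\le\nu^{N-2}$.

**Corollary 3.3.** *In Theorem 3.2, suppose $6\le r<\infty$ and $N-3\le2/r$. On any interval $J\subset[0,T_0]$, for every $t'\in J$ and smooth $w$,*
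$$\|w\|_{L^2L^r}+\|\boldsymbol\partial w\|_{L^\infty L^2}\lesssim\|\boldsymbol\partial w(t')\|_{L^2}+\|L_{\tilde V}w\|_{L^1L^2}.\tag{3.4}$$
*The same holds with $\Box$ in place of $L_{\tilde V}$.*

*Proof.* We have $\Box_{\tilde{\mathbf g}}w=-L_{\tilde V}w+O(|\boldsymbol\partial\tilde V||\boldsymbol\partial w|)$. By the energy inequality and Duhamel's principle, it suffices to treat solutions of $\Box_{\tilde{\mathbf g}}w=0$ with unit energy. For $\nu\ge2$, interpolate (3.3) with $\|P_\nu w\|_{L^2L^2}\lesssim\nu^{-1}$ to get
$$\|P_\nu w\|_{L^2L^r}\lesssim\nu^{(N-3)(1-2/r)-2/r}.$$
This is summable. Also $\|P_1w\|_{L^r}\lesssim\|\partial w\|_{L^2}$. The estimate for $\Box$ is classical. ∎

## 4. Bootstrap Assumptions and Energy Estimates

### 4.1. Choice of Parameters

The free wave $\psi$ keeps its Sobolev regularity. We may therefore decrease $\sigma$ and assume $s\le\sigma<4$, with (1.2) still valid. Fix
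$$\gamma=\frac2\sigma-\frac12\in\Big(0,\frac16\Big),\qquad\varepsilon=\frac{s-3-\gamma}{10}\in\Big(0,\frac1{20}\Big),$$
$$r=\frac3\varepsilon,\qquad\frac1{r_*}=\frac12-\frac1r,\qquad N=3+\frac\varepsilon4.$$
Then Corollary 3.3 applies, and $H^{s-3}\subset L^{r_*}$.

### 4.2. Bootstrap Assumptions

Let $K_1\subset\mathcal R$ be a compact neighborhood of $K$. Let $U$ be a smooth solution on $I=[0,T_*]$, $T_*\le1$, with data as in Theorem 1.1. Through Section 7 we assume
$$V\in K_1,\qquad\sup_I\|U[t]\|_{H^3\times H^2}\le D+1,\qquad\|\boldsymbol\partial V\|_{L^2L^\infty}\le1.\tag{4.1}$$
Implicit constants depend on $s,\sigma,D,K_1$ and the equation, but not on $T_*$. We write
$$\|w\|_*=\|\boldsymbol\partial w\|_{L^\infty L^2}+\|L_Vw\|_{L^2L^2}.$$

### 4.3. Energy Estimates on Constant-time Hypersurfaces

**Proposition 4.1.** *Under (4.1),*
$$\sup_I\big(\|U[t]\|_{s,\sigma}+\|\boldsymbol\partial p(t)\|_{H^{s-2}}\big)\lesssim1,\qquad\|P_\lambda p\|_*\lesssim\lambda^{2-s}.$$

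*Proof.* Let $a=s-2$ and $\mathcal N(t)=1+\|\boldsymbol\partial V(t)\|_{H^a}$. We have $\boldsymbol\partial p=B(V):\boldsymbol\partial V$, and $\|\boldsymbol\partial\omega\|_{H^a}\lesssim1$ because $\sigma\ge s$. Lemma 3.1(ii) with $Z=\boldsymbol\partial U$ gives
$$\mathcal N\approx1+\|\boldsymbol\partial p\|_{H^a}.$$
By (2.2), $L_VP_\nu p=P_\nu Q+[P_\nu,g^{jk}]\partial_j\partial_kp$. Hence (3.1) and (3.2) give
$$\big\|\nu^a\|L_VP_\nu p\|_{L^2}\big\|_{\ell^2_\nu}\lesssim\|\boldsymbol\partial V\|_{L^\infty}\mathcal N.\tag{4.2}$$
Apply (2.3) to $P_\nu p$ and sum. This yields $\mathcal N(t)\lesssim1+\int_0^t\|\boldsymbol\partial V\|_{L^\infty}\mathcal N$, so $\mathcal N\lesssim1$. The last claim follows from (4.2) and (4.1). ∎

## 5. Reduction of the Strichartz Estimates

The main estimate is the following.

**Theorem 5.1 (Frequency-localized Strichartz estimate).** *Assume (4.1). Let $\lambda\ge2$, and let $w$ be smooth and real with spatial Fourier support in $\{\lambda/2\le|\xi|\le2\lambda\}$. Then, on $I$,*
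$$\|w\|_{L^2L^\infty}\lesssim\lambda^{\gamma+3\varepsilon}\|w\|_*.$$

### 5.1. Theorem 5.1 Implies Theorem 1.1

Theorem 5.1, Proposition 4.1 and the Strichartz estimates for free waves give
$$\|P_\lambda\partial p\|_{L^2L^\infty}+\|P_\lambda\boldsymbol\partial^2\psi\|_{L^2L^\infty}\lesssim\lambda^{-7\varepsilon}.\tag{5.1}$$
(For $\lambda=1$, use Bernstein's inequality.) By Lemma 3.1(ii) with $Z=\partial U$, we get $\|\partial V\|_{L^2C^\varepsilon}\lesssim1$. Since $\partial_t^2V=\Delta V+\partial^2p$,
$$\lambda\|P_\lambda V\|_{L^2L^\infty}+\lambda^{-1}\|\partial_t^2P_\lambda V\|_{L^2L^\infty}\lesssim\lambda^{-\varepsilon}.$$
For $\lambda\ge T_*^{-1}$, Taylor's formula in time shows that the left side also controls $\|\partial_tP_\lambda V\|_{L^2L^\infty}$. For $\lambda<T_*^{-1}$, Bernstein's inequality gives $\|P_\lambda\boldsymbol\partial V\|_{L^2L^\infty}\lesssim T_*^{1/2}\lambda^{7/2-s}$. Summing,
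$$\|\boldsymbol\partial V\|_{L^2L^\infty}\lesssim T_*^\varepsilon.$$

Next, $\|V(t)-V(0)\|_{L^\infty}\le T_*^{1/2}$. Also $U[t]-U[0]$ is $O(T_*)$ in $H^{s-1}\times H^{s-2}$, hence $O(T_*^{s-3})$ in $H^3\times H^2$ by interpolation. All of (4.1) is therefore strictly improved when $T_*\le T(D,K)$. By continuity and the continuation criterion, smooth solutions exist on $[0,T]$. They satisfy (1.3) by Proposition 4.1, (5.1) and $\partial_t^2U=\Delta U+\nabla p$.

For two solutions satisfying (1.3), smooth or not, (2.1) gives
$$|L_V(\phi-\phi')|\lesssim|V-V'|\,\big(|\partial^2\phi'|+|\partial^2\psi'|\big)+|\partial^2(\psi-\psi')|.$$
Since $\psi-\psi'$ is a free wave, (2.3) and Grönwall's inequality give (1.4) and uniqueness.

For rough data, mollify and slightly enlarge $K$. By (1.3), (1.4) and interpolation, the smooth solutions converge in $C([0,T];H^3\times H^2)$. The limit solves (1.1) and inherits (1.3). ∎

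### 5.2. Reduction to an Interaction Estimate and a Local Estimate

Fix $\lambda$ and $w$ as in Theorem 5.1. Set
$$\mu=\lambda^{2/\sigma},\qquad\tau=\lambda^{-2\gamma},\qquad\eta=\lambda^{-\varepsilon}.$$
These satisfy
$$\mu^{8-2\sigma}=\tau^{-4},\qquad\mu^{4-2\sigma}=(\lambda\tau)^{-2}.\tag{5.2}$$
Bernstein's inequality gives $\|w\|_{L^2L^\infty}\lesssim(T_*\lambda)^{1/2}\|w\|_*$. So we may assume that $\lambda$ is large and $T_*\ge\eta^{-3}\lambda^{-1}$.

Consider the array of free waves
$$\Psi=\big(\mu^{\sigma-4}\partial^3P_{\le\mu}\psi,\ \mu^{\sigma-2}\partial P_{>\mu}\psi\big).$$
Its energy density $e=\frac12|\boldsymbol\partial\Psi|^2$ satisfies
$$\int e\,dx\lesssim1,\qquad\partial_te=\operatorname{div}j,\qquad|j|\le e.\tag{5.3}$$
Define the local energy of the slower wave and a density for the faster wave by
$$E(t,x)=\int\frac{e(t,y)\,dy}{1+|x-y|^2/\tau^2},\qquad e_w=|\partial_tw|^2+\sum_{k=0}^3\lambda^{2-2k}|\partial^kw|^2.$$
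By (5.3), $E\lesssim1$ and $|\boldsymbol\partial E|\lesssim E/\tau$. Thus $E$ varies by a bounded factor on sets of diameter $O(\tau)$.

**Proposition 5.2 (Interaction estimate).**
$$\iint_{I\times\mathbb R^3}E\,e_w\lesssim\tau\|w\|_*^2.$$

**Proposition 5.3 (Local Strichartz estimate).** *Suppose $[t_0,t_0+\eta h]\subset I$ and*
$$\lambda^{-1}\le h\le\eta^2\tau,\qquad hE(t_0,x_0)\le\eta^2\tau^2.\tag{5.4}$$
*Let $\mathcal C=[t_0,t_0+\eta h]\times(x_0+B_h)$, and let $\mathcal C^*$ be the same cylinder with radius $2h$. Then*
$$\|w\|_{L^2L^r(\mathcal C)}^2\lesssim\eta^{-1}\iint_{\mathcal C^*}\big(h^{-1}e_w+|L_Vw|^2\big).$$

*Proof of Theorem 5.1 from these propositions.* Divide $I$ into equal intervals of length $l$, with $\frac12\min(\tau,T_*)\le l\le\tau$. Divide $\mathbb R^3$ into cubes of side $\tau$. For each resulting box $\mathcal Q$ put
$$E_{\mathcal Q}=\sup_{\mathcal Q}E,\qquad n_{\mathcal Q}=\big\lceil\eta^{-3}(1+l\tau^{-2}E_{\mathcal Q})\big\rceil,\qquad h_{\mathcal Q}=\frac l{\eta\,n_{\mathcal Q}}.$$
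Then $h_{\mathcal Q}^{-1}$ lies between $\eta^{-2}(l^{-1}+\tau^{-2}E_{\mathcal Q})$ and twice that number. In particular $h_{\mathcal Q}^{-1}\lesssim\eta\lambda+\lambda^{2\varepsilon+4\gamma}=o(\lambda)$. So (5.4) holds with $h=h_{\mathcal Q}$ at every point of $\mathcal Q$.

Cover $\mathcal Q$ by cylinders $\mathcal C$ of this size, in $n_{\mathcal Q}$ time layers. We can arrange that the $\mathcal C^*$ have bounded overlap and lie within distance $\tau$ of $\mathcal Q$. Since $r\ge2$, Propositions 5.3 and 5.2 give
$$\|w\|_{L^2L^r}^2\le\sum_{\mathcal C}\|w\|_{L^2L^r(\mathcal C)}^2\lesssim\eta^{-3}\iint\Big[(T_*^{-1}+\tau^{-1}+\tau^{-2}E)\,e_w+|L_Vw|^2\Big]\lesssim\eta^{-3}\tau^{-1}\|w\|_*^2.$$
Passing from $L^r$ to $L^\infty$ costs $\lambda^{3/r}=\lambda^\varepsilon$, which proves the theorem. ∎

## 6. Interaction of the Faster and Slower Waves

*Proof of Proposition 5.2.* Let $\kappa>0$ be a small constant. Using smooth even multipliers, split $w$ into finitely many real pieces $u$. We choose them so that, after a rotation, each has Fourier support in
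$$|\xi_1|\ge\lambda/4,\qquad|\xi|\le2\lambda,\qquad|(\xi_2,\xi_3)|\le\kappa\lambda.$$
The commutator of such a multiplier with $g$ has $L^2$ operator norm $O(\lambda^{-1}\|\partial g\|_{L^\infty})$. Hence $\|u\|_*\lesssim\|w\|_*$, and it suffices to treat one piece.

Define
$$m(t,x_1)=\int\arctan\Big(\frac{x_1-y_1}\tau\Big)e(t,y)\,dy.$$
In this proof subscripts on $m$ and $u$ denote derivatives. By (5.3),
$$|m|\lesssim1,\qquad|m_t|\le m_1,\qquad E\le\tau m_1.\tag{6.1}$$
Differentiate $\int m\,u_tu_1\,dx$ in time and integrate by parts. With $a,b$ summed over $\{2,3\}$,
$$-\frac d{dt}\int m\,u_tu_1=\int\Big[\frac{m_1}2\big(u_t^2+g^{11}u_1^2-g^{ab}u_au_b\big)-m_tu_tu_1\Big]+\mathrm{Err},$$
where
$$|\mathrm{Err}|\lesssim\|\partial g\|_{L^\infty}\|\partial u\|_{L^2}^2+\|L_Vu\|_{L^2}\|\partial u\|_{L^2}.$$

The separation of the two speeds gives $g^{11}\ge1+c$. Therefore
$$\tfrac12(u_t^2+g^{11}u_1^2)-|u_tu_1|\gtrsim u_t^2+u_1^2.$$
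Integrating in time and using (6.1), we get
$$\iint m_1(u_t^2+u_1^2)\le C\|u\|_*^2+C\iint m_1(u_2^2+u_3^2),\tag{6.2}$$
with $C$ independent of $\kappa$.

Since $\tau\ge\lambda^{-1}$, we have $m_1(t,x_1+y)\le2(1+\lambda^2y^2)\,m_1(t,x_1)$. So a multiplier with symbol $\zeta(\xi/\lambda)$, $\zeta\in C_c^\infty$, is bounded on $L^2(m_1dx)$, uniformly in $\lambda$. By the support condition on $u$,
$$\int m_1\lambda^{2-2k}|\partial^ku|^2\lesssim\int m_1u_1^2\qquad(0\le k\le3),\tag{6.3}$$
uniformly in $\kappa$. As $m_1$ does not depend on $(x_2,x_3)$, Plancherel's theorem in these variables gives
$$\int m_1(u_2^2+u_3^2)\le\kappa^2\lambda^2\int m_1u^2\lesssim\kappa^2\int m_1u_1^2.$$
For small $\kappa$ the last term of (6.2) is absorbed. Then (6.3) gives $\iint m_1e_u\lesssim\|u\|_*^2$. Since $E\le\tau m_1$, the proof is complete. ∎

## 7. The Rescaled Solution and the Local Strichartz Estimate

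Assume (5.4). For a function $f$ write $f^h(t,x)=h^{-1}f(t_0+ht,x_0+hx)$. Put
$$J=[0,\eta],\qquad\Lambda=\lambda h\ge1,\qquad V_h=\partial U^h,\qquad p_h=H(V_h).$$
Then $U^h$ solves (1.1) on $J$. By (4.1), Proposition 4.1 and $h\le1$,
$$\|\boldsymbol\partial V_h\|_{L^2L^\infty}+\|\boldsymbol\partial V_h\|_{L^\infty L^6}+\|\partial^2p_h\|_{L^\infty L^{r_*}}\lesssim1.\tag{7.1}$$
Fix an integer $n\ge4/\varepsilon$ and let $R=2n+2$.

### 7.1. Construction of the Comparison Solution

**Lemma 7.1.** *For $M$ in a compact subset of $\mathcal R$ there are vector fields $Z_M$, bounded in $C_c^\infty$, with $Z_M=xM$ on $B_R$ and with $\partial Z_M$ in a fixed compact subset of $\mathcal R$.*

*Proof.* Given $M_0$, choose a smooth path $\Gamma:\mathbb R\to\mathcal R$ equal to $M_0$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. The field $x\,\Gamma(\epsilon\log|x|)$ has gradient $\Gamma+O(\epsilon)$, so it works for small $\epsilon$. For $M$ near $M_0$, add a fixed cutoff times $x(M-M_0)$. Conclude by compactness. ∎

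For a pair $(Z_0,Z_1)$ let $\Pi(Z_0,Z_1)=(a+xM,\,b)$. The constants are chosen so that $Z_0-a-xM$, its gradient, and $Z_1-b$ have mean zero on $B_{2R}$. Subtracting $a+bt$ from $U^h$ changes neither the equation nor $V_h$, so we assume $\Pi U^h[0]=(xM,0)$. Since $V$ is bounded in $C^{1/2}$,
$$|V_h(0,x)-M|\lesssim h^{1/2}\quad\text{on }B_{2R}.$$
For large $\lambda$, $M$ therefore lies in a fixed compact subset of $\mathcal R$.

Let $U_\flat=U-P_{>\mu}\psi$. Take $\chi\in C_c^\infty(B_{2R})$ equal to $1$ on $B_R$, and define
$$\tilde U[0]=(Z_M,0)+\chi\,(1-\Pi)U_\flat^h[0].$$

**Lemma 7.2.** *We have $\|\tilde U[0]\|_{N,N+1}\lesssim1$ and $\partial\tilde U(0)=\partial Z_M+O(h^{1/2})$. Moreover,*
$$d:=\|(U^h-\tilde U)[0]\|_{H^2\times H^1(B_R)}\lesssim\eta\Lambda^{-1}.$$

*Proof.* Scaling and Proposition 4.1 give
$$\|\boldsymbol\partial\partial U_\flat^h(0)\|_{L^6}+\|\boldsymbol\partial\partial^2U_\flat^h(0)\|_{H^{s-3}}\lesssim h^{1/2}.$$
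By Poincaré's inequality, $(1-\Pi)U^h_\flat[0]$ multiplied by $\chi$ or by $\partial\chi$ is $O(h^{1/2})$ in $H^s\times H^{s-1}$. This proves the claim about $\partial\tilde U(0)$.

The norm $\|\tilde U[0]\|_{N,N+1}$ is controlled by the $H^N\times H^{N-1}$ norms of $\tilde U[0]$ and its curl. So it remains to bound
$$\Omega=\chi\operatorname{curl}(1-\Pi)U_\flat^h[0]$$
in that space. Up to constants, the curl here is that of $(P_{\le\mu}\psi)^h[0]$. By (5.2) and (5.4),
$$\|\boldsymbol\partial\partial^3(P_{\le\mu}\psi)^h(0)\|^2_{L^2(B_{2R})}\lesssim h^3\tau^{-4}E(t_0,x_0)\le\eta^6.$$
Together with $h^{1/2}\le\eta$, this gives $\|\Omega\|_{H^3\times H^2}\lesssim\eta$. Crudely, $\|\Omega\|_{H^4\times H^3}\lesssim\mu^2\le\lambda^2$. Interpolation gives
$$\|\Omega\|_{H^N\times H^{N-1}}\lesssim\eta^{1-\varepsilon/4}\lambda^{\varepsilon/2}\le1.$$

On $B_R$ we have $(U^h-\tilde U)[0]=(1-\Pi)(P_{>\mu}\psi)^h[0]$. By Poincaré's inequality, (5.2) and (5.4),
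$$d^2\lesssim\|\boldsymbol\partial\partial(P_{>\mu}\psi)^h(0)\|^2_{L^2(B_{2R})}\lesssim h^{-1}(\lambda\tau)^{-2}E(t_0,x_0)\le\eta^2\Lambda^{-2}.\qquad∎$$

Theorem 3.2 now provides a solution $\tilde U$ on $[0,T_0]$, with bounds independent of $\lambda,h,t_0,x_0$. For large $\lambda$ we have $J\subset[0,T_0]$. Integrating $\partial_tV_h$ and $\partial_t\tilde V$ in time gives
$$|V_h-M|+|\tilde V-M|\lesssim\eta^{1/2}\quad\text{on }J\times B_R.\tag{7.2}$$

### 7.2. The Difference Estimate

**Lemma 7.3.** $\|V_h-\tilde V\|_{L^2L^r(J\times B_2)}\lesssim\eta\Lambda^{-1}$.

*Proof.* Let $Z=U^h-\tilde U$ and $q=p_h-H(\tilde V)$. With time norms taken over $J$, set
$$X_\rho=\|Z[\cdot]\|_{L^\infty(H^2\times H^1)(B_\rho)}+\|\partial Z\|_{L^2L^r(B_\rho)}.$$
The bounds on $U^h$ and $\tilde U$, together with $\Box Z=\nabla q$, give $X_R\lesssim1$. We claim that
$$X_\rho\lesssim d+\eta^{1/2}X_{\rho+2}\qquad(2\le\rho\le R-2).\tag{7.3}$$
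Iterating $n$ times then gives $X_2\lesssim d+\eta^{n/2}\lesssim\eta\Lambda^{-1}$, because $\eta^{n/2}\le\lambda^{-2}$.

*Step 1: the pressure and the curl.* We have
$$\boldsymbol\partial q=B(\tilde V):\boldsymbol\partial\partial Z+O(|\partial Z||\boldsymbol\partial V_h|).\tag{7.4}$$
By (7.1), on each ball and at each time, the $L^2$ norms of $q$ and $\boldsymbol\partial q$ are controlled by the $H^2\times H^1$ norm of $Z[t]$. By (2.2),
$$L_{\tilde V}q=\big(g^{jk}(V_h)-g^{jk}(\tilde V)\big)\partial_j\partial_kp_h+Q(V_h)-Q(\tilde V).$$
On $J\times B_{\rho+2}$, the $L^2L^2$ norm of the right side is bounded by a constant times
$$\|\partial Z\|_{L^2L^r}\|\partial^2p_h\|_{L^\infty L^{r_*}}+\|\boldsymbol\partial\partial Z\|_{L^\infty L^2}\|\boldsymbol\partial(V_h,\tilde V)\|_{L^2L^\infty}+\|\partial Z\|_{L^\infty L^6}\|\boldsymbol\partial V_h\|^2_{L^\infty L^6}.$$
This is $O(X_{\rho+2})$.

Multiply $q$ by a cutoff supported in $B_{\rho+2}$ and equal to $1$ on $B_{\rho+1}$. The commutator is also $O(X_{\rho+2})$ in $L^2L^2$. Passing to $L^1L^2$ gains the factor $|J|^{1/2}=\eta^{1/2}$. The same argument applies to $\operatorname{curl}Z$, which is a free wave. By (3.4),
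$$\|(q,\operatorname{curl}Z)\|_{L^2L^r(B_{\rho+1})}+\|\boldsymbol\partial(q,\operatorname{curl}Z)\|_{L^\infty L^2(B_{\rho+1})}\lesssim d+\eta^{1/2}X_{\rho+2}.\tag{7.5}$$

*Step 2: lower-order terms.* Since $\partial_t^2Z=\Delta Z+\nabla q$, the difference $\boldsymbol\partial Z(t)-\boldsymbol\partial Z(0)$ is $O(\eta X_{\rho+1})$ in $L^2(B_{\rho+1})$. It is $O(X_{\rho+1})$ in $H^1(B_{\rho+1})$. Interpolation, integration in time and the embedding $H^2\subset L^r$ give, on $B_{\rho+1}$,
$$\|\boldsymbol\partial Z\|_{L^\infty L^3}+\|Z\|_{L^\infty L^2}+\|Z\|_{L^2L^r}\lesssim d+\eta^{1/2}X_{\rho+1}.\tag{7.6}$$

*Step 3: recovery of $Z$.* By (7.2) and (7.4),
$$B(M):\partial Z=q+O(\eta^{1/2}|\partial Z|),$$
$$B(M):\partial\boldsymbol\partial Z=\boldsymbol\partial q+O\big(\eta^{1/2}|\boldsymbol\partial\partial Z|+|\partial Z||\boldsymbol\partial V_h|\big).$$
Apply Lemma 3.1(i) to $Z$ in $L^r$ and to $\boldsymbol\partial Z$ in $L^2$. Bound the last product by $\|\partial Z\|_{L^3}\|\boldsymbol\partial V_h\|_{L^6}$. With (7.5) and (7.6), this proves (7.3). ∎

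### 7.3. Proof of Proposition 5.3

We have
$$L_{\tilde V}w^h=L_{V_h}w^h+O(|V_h-\tilde V||\partial^2w^h|).$$
By Lemma 7.3 and the Gagliardo–Nirenberg inequality, the last term has $L^1L^2(J\times B_2)$ norm at most a constant times
$$\eta\Lambda^{-1}\|\partial^2w^h\|_{L^2L^{r_*}}\lesssim\eta\Lambda^{3/r}\big(\Lambda^{-1}\|\partial^2w^h\|_{L^2L^2}+\Lambda^{-2}\|\partial^3w^h\|_{L^2L^2}\big).$$
Here $\eta\Lambda^{3/r}\le1$.

Apply (3.4) to $w^h$ times a cutoff supported in $B_2$ and equal to $1$ on $B_1$. Choose $t'\in J$ at which the energy of this function is at most its average over $J$. We obtain
$$\|w^h\|^2_{L^2L^r(J\times B_1)}\lesssim\eta^{-1}\iint_{J\times B_2}\Big(|w^h|^2+|\boldsymbol\partial w^h|^2+\frac{|\partial^2w^h|^2}{\Lambda^2}+\frac{|\partial^3w^h|^2}{\Lambda^4}+|L_{V_h}w^h|^2\Big).$$
Since $\Lambda\ge1$, undoing the scaling gives
$$h^{-3-6/r}\|w\|^2_{L^2L^r(\mathcal C)}\lesssim\eta^{-1}h^{-4}\iint_{\mathcal C^*}\big(e_w+h^2|L_Vw|^2\big).$$
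As $h\le1$, Proposition 5.3 follows. This completes the proof of Theorem 1.1. ∎

## 8. Norm Inflation below the Threshold

We prove Theorem 1.2. The parameters of Sections 4–7 are no longer in force. For the given $G$, the function $\theta=\operatorname{div}U$ solves
$$\partial_t^2\theta=\Delta\big((c_1^2+|\omega|^2)\theta+\theta^2\big),\qquad\Box\omega=0.\tag{8.1}$$
Write $x=(x_1,x')$, and let $\Delta'$ be the Laplacian in $x'$. Fix $\chi\in C_c^\infty(\mathbb R^2)$ with $0\le\chi\le1$ and $\chi=1$ on the unit disc.

Let $\psi_{\rm rot}$ be a free wave with smooth, compactly supported, divergence-free data equal to $(\frac12e_1\times x,\,0)$ on $B_{c_1+5}$. Its curl is $e_1$ on $[0,1]\times B_{c_1+4}$. Fix $\beta\in(0,1)$ so that $\beta\psi_{\rm rot}[0]$ has norm at most $\delta/3$ in $H^\sigma\times H^{\sigma-1}$. Put $c=(c_1^2+\beta^2)^{1/2}$.

### 8.1. The Burgers Profile

For functions of $(Y,X)\in\mathbb R\times\mathbb R^2$ write $[f]=\||D_Y|^{s-1}f\|_{L^2}$. Take $f_0\in C_c^\infty(\mathbb R)$ with $\min f_0'=-1/\delta$, and solve
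$$v_t+vv_Y=0,\qquad v(0)=f_0(Y)\chi(X).$$
The solution is smooth and compactly supported for $t<\delta$. For $|X|\le1$ it is a fixed one-dimensional solution, whose $L^2$ norm is conserved and whose slope blows up at $t=\delta$. By Sobolev embedding, $[v(t)]\to\infty$ as $t\uparrow\delta$.

Choose $b>0$, and then $t_1\in(0,\delta)$, so that
$$(c+c^2)\,b\,[v(0)]\le\delta/3,\qquad cb\,[v(t_1)]>1/\delta.\tag{8.2}$$
By Fatou's lemma there is $\eta_0>0$ such that
$$\|f-v(t_1)\|_{L^2}\le\eta_0\quad\Longrightarrow\quad cb\,[f]>1/\delta.\tag{8.3}$$

Put $A=1+\sup_{t\le t_1}\|v_Y\|_{L^\infty}$. Let $\eta>0$ be small. It will be fixed in Section 8.5 in terms of $c,\beta,A,\eta_0$ only.

Let $v^\sharp=a(D_Y)v$, where $a\in C_c^\infty(\mathbb R\setminus\{0\})$ is even and $0\le a\le1$. If $a=1$ on a large enough compact set, then on $[0,t_1]$
$$\|v^\sharp-v\|_{L^2}+\|v^\sharp_t+v^\sharp v^\sharp_Y\|_{L^2}\le\eta,\qquad\|v^\sharp_Y\|_{L^\infty}\le A.\tag{8.4}$$

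### 8.2. A Periodic Lens

**Lemma 8.1.** *There are $\kappa>0$, a smooth $1$-periodic function $q(z)$, and a real function $u(t,z,Y,X)$ with the following properties. It is smooth in $(t,z)\in[0,t_1]\times\mathbb R$ with values in the Schwartz space, and $1$-periodic in $z$. Its $Y$-frequencies lie in $\operatorname{supp}a$, and $u(t,0)=v^\sharp(t)$. Finally,*
$$2u_{zY}+\kappa\Delta_Xu+\kappa^{-1}q(z)|X|^2u_{YY}=0,\tag{8.5}$$
$$\int_0^1\sup_t\|u_t+uu_Y\|_{L^2}\,dz\le2\eta,\qquad\int_0^1\sup_t\|u_Y\|_{L^\infty}\,dz\le2A.\tag{8.6}$$

*Proof.* Let $\Phi(t,\varphi,Y,X)$ solve
$$2\Phi_{\varphi Y}+\Delta_X\Phi+|X|^2\Phi_{YY}=0,\qquad\Phi|_{\varphi=0}=v^\sharp(t).$$
If $k$ is the Fourier variable dual to $Y$, this reads
$$i\hat\Phi_\varphi=\Big(-\frac1{2k}\Delta_X+\frac k2|X|^2\Big)\hat\Phi.$$
After dilation by $|k|^{1/2}$, the operator is $\operatorname{sgn}k$ times the two-dimensional Hermite operator, with eigenvalues $1,2,\dots$. Hence $\Phi$ is real, $2\pi$-periodic in $\varphi$, and smooth with values in the Schwartz space. It does not depend on $\kappa$.

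Let $\mathcal B$ be the set of $z$ within $\kappa^3$ of $\frac12+\mathbb Z$. Take a smooth $1$-periodic $\zeta\ge0$, supported in $\mathcal B$, with mean $1$. Define $\rho>0$, $\varphi$ and $q$ by
$$\rho^{-2}=1+\Big(\frac{2\pi}\kappa-1\Big)\zeta,\qquad\varphi(z)=\kappa\int_0^z\rho^{-2},\qquad q=\frac{\kappa^2}{\rho^4}-\frac{\rho''}\rho.$$
We use the classical lens transform (see [7]):
$$u=\frac1\rho\,\Phi\Big(t,\ \varphi(z),\ Y+\frac{\rho'}{2\kappa\rho}|X|^2,\ \frac X\rho\Big).$$
Direct differentiation gives
$$2u_{zY}+\kappa\Delta_Xu=\Big(\frac{\rho''}{\kappa\rho}-\frac\kappa{\rho^4}\Big)|X|^2u_{YY},$$
which is (8.5). Since $\varphi(z+1)=\varphi(z)+2\pi$, the function $u$ is periodic.

Off $\mathcal B$ we have $\rho=1$ and $\operatorname{dist}(\varphi,2\pi\mathbb Z)\le\kappa$. There $(u,u_t)=(v^\sharp,v^\sharp_t)+O(\kappa)$ in every Schwartz seminorm. On $\mathcal B$ both integrands in (8.6) are $O(\rho^{-1})$, uniformly in $\kappa$. By Cauchy–Schwarz,
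$$\int_{\mathcal B\cap[0,1]}\rho^{-1}\le\Big(2\kappa^3\cdot\frac{2\pi}\kappa\Big)^{1/2}\le4\kappa.$$
So (8.6) follows from (8.4) when $\kappa$ is small. ∎

These objects are now fixed, and implicit constants may depend on them. Let $\alpha=s-3$, so that $0<\alpha<\frac16$. Define
$$\ell=b\lambda^{-1/2-\alpha},\qquad\tau=\kappa\lambda\ell^2/c\approx\lambda^{-2\alpha},\qquad\mu=\lambda^{-\varepsilon}/\ell.$$
We let $\lambda\to\infty$ through values for which $t_1/\tau$ is an integer. We have
$$\tau^{-2}\mu^{\sigma-4}\approx\lambda^{\sigma(s-5/2)-2+(4-\sigma)\varepsilon},$$
and $\sigma(s-\frac52)<2$ by hypothesis. Thus, for small fixed $\varepsilon>0$, we have $\tau^{-1}\le\mu$ for large $\lambda$, and
$$\tau^{-2}\mu^{\sigma-4},\quad\tau^{-2}\mu^{-1},\quad\lambda\tau^{-4}\mu^{-4},\quad\lambda^{-1}\tau^{-2},\quad(\lambda\tau\ell)^{-1}\ \longrightarrow\ 0.\tag{8.7}$$
The last four limits use only $\alpha<\frac16$.

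### 8.3. The Slower Wave

The plane $\Sigma=\{x_1=ct\}$ is spacelike for $\Box$. Take $\chi_0\in C_c^\infty(\mathbb R)$ equal to $1$ on $[0,1]$. Solve $\Box F=0$ with the following Cauchy data on $\Sigma$:
$$F=F_0:=-\frac{q(t/\tau)\chi_0(t)}{32\beta\tau^2}\,|x'|^4\chi(\mu x'),\qquad\partial_1F=0.$$

A Lorentz boost turns $\Sigma$ into a time slice. The normal derivative of $F$ on it is a constant multiple of a tangential derivative of $F_0$. So the Fourier amplitudes of the two half-waves of $F$ are $O(|\hat F_0|)$. Expanding $q$ in a Fourier series and using $\tau^{-1}\le\mu$, we find
$$\||\xi|^k\hat F_0\|_{L^1}\lesssim\tau^{-2}\mu^{k-4},\qquad\||\xi|^k\hat F_0\|_{L^2}\lesssim\tau^{-2}\mu^{k-5}.$$
Energy is conserved between $\Sigma$ and $\{t=0\}$. Hence, for $k\ge1$,
$$\|\boldsymbol\partial^kF\|_{L^\infty}\lesssim\tau^{-2}\mu^{k-4},\qquad\|\boldsymbol\partial^kF(0)\|_{L^2}\lesssim\tau^{-2}\mu^{k-5}.\tag{8.8}$$

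Set
$$\psi=\beta\psi_{\rm rot}+(0,\partial_3F,-\partial_2F).$$
This is a divergence-free free wave with smooth, compactly supported data. By (8.8) and interpolation,
$$\|\psi[0]\|_{H^\sigma\times H^{\sigma-1}}\le\delta/3+O(\tau^{-2}\mu^{\sigma-4})=\delta/3+o(1).\tag{8.9}$$

Write $c_1^2+|\operatorname{curl}\psi|^2=c^2+W$, and put $W_0=\tau^{-2}q(t/\tau)|x'|^2$. For $0\le t\le1$,
$$|W|+|\boldsymbol\partial W|\le C_\beta+o(1),\tag{8.10}$$
where $C_\beta$ depends only on $\beta\psi_{\rm rot}$.

Consider the tube $\mathcal T=\{0\le t\le1,\ |x_1-ct|\le1,\ |x'|\le\mu^{-1}\}$. There
$$W=-2\beta\Delta'F+O(|\partial^2F|^2).$$
On $\Sigma\cap\mathcal T$, the term $-2\beta\Delta'F$ equals $W_0$ and its $\partial_1$ derivative vanishes. Taylor's formula and (8.8) give
$$|W-W_0|\lesssim\tau^{-2}|x_1-ct|^2+\tau^{-4}\mu^{-4},\qquad|\partial(W-W_0)|\lesssim\tau^{-2}\mu^{-1}\quad\text{on }\mathcal T.\tag{8.11}$$

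### 8.4. The Faster Wave

Use the variables $Y=\lambda(x_1-ct)$ and $X=x'/\ell$. If $f(x)=c\lambda^{-1}\tilde f(Y,X)$, then
$$\|f\|_{L^2}=\mathfrak n\|\tilde f\|_{L^2},\qquad\||D_1|^{s-1}f\|_{L^2}=cb\,[\tilde f],\qquad\mathfrak n:=cb\lambda^{1-s}.\tag{8.12}$$
Define
$$\Theta=c\lambda^{-1}u(t,t/\tau,Y,X),\qquad\phi[0]=\nabla\Delta^{-1}\Theta[0].$$
These data are Schwartz, because their frequencies avoid a neighborhood of $\xi_1=0$.

With $\mathcal D=\partial_t+c\partial_1$, we have $\mathcal D\Theta=c\lambda^{-1}(u_t+\tau^{-1}u_z)$. Since $\lambda\ell\to\infty$ and $\lambda\tau\to\infty$,
$$\|\phi(0)\|_{H^s}+\|\partial_t\phi(0)\|_{H^{s-1}}\longrightarrow(c+c^2)\,b\,[v^\sharp(0)]\le\delta/3.$$
Together with (8.9), this gives $\|U[0]\|_{s,\sigma}\le\delta$ for large $\lambda$. By (8.6) we also have
$$\int_0^{t_1}\|\partial_t\Theta\|_{L^\infty}\,dt\le2c^2A+o(1).\tag{8.13}$$

**Lemma 8.2.** *The residual $\mathcal P=\partial_t^2\Theta-\Delta\big((c^2+W)\Theta+\Theta^2\big)$ satisfies*
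$$\int_0^{t_1}\|\mathcal P\|_{\dot H^{-1}}\,dt\le(4c\eta+o(1))\,\mathfrak n.$$

*Proof.* Use $\partial_t^2-c^2\partial_1^2=\mathcal D^2-2c\partial_1\mathcal D$. By (8.5) and the definition of $\tau$, the $u_z$ part of $2c\partial_1\mathcal D\Theta$ cancels $c^2\Delta'\Theta+W_0\partial_1^2\Theta$. What remains is
$$\mathcal P=-2c\,\partial_1\big[c\lambda^{-1}(u_t+uu_Y)\big]+\mathcal D^2\Theta-\Delta'(W_0\Theta+\Theta^2)-\Delta\big((W-W_0)\Theta\big).$$
We estimate the four terms in $\dot H^{-1}$.

1. By (8.6), the time integral of the first is at most $4c\eta\,\mathfrak n$.
2. The second has frequency $|\xi_1|\gtrsim\lambda$, so it is $O(\lambda^{-1}\tau^{-2}\mathfrak n)$.
3. Since $|W_0|\lesssim(\lambda\tau)^{-1}|X|^2$, the third is $O((\lambda\tau\ell)^{-1}\mathfrak n)$.
4. The norm of the fourth is $\|\partial((W-W_0)\Theta)\|_{L^2}$. By (8.11), the tube contributes $O\big((\lambda^{-1}\tau^{-2}+\lambda\tau^{-4}\mu^{-4}+\tau^{-2}\mu^{-1})\mathfrak n\big)$. Outside it, $|X|\ge\lambda^\varepsilon$ or $|Y|\ge\lambda$, so (8.10) and the Schwartz decay of $u$ give $o(\mathfrak n)$.

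The lemma now follows from (8.7). ∎

### 8.5. Proof of Theorem 1.2

Suppose that a solution with these data satisfies $\|\phi(t)\|_{H^s}\le1/\delta$ on $[0,\delta]$. Its curl part is the free wave $\psi$ above. By (8.1), the difference $d=\theta-\Theta$ has zero data and solves
$$\partial_t^2d=\Delta\big((c^2+W+2\Theta)d+d^2\big)-\mathcal P.$$
We use a relative energy, as in Dafermos [8]:
$$\mathcal E=\frac12\|\partial_td\|_{\dot H^{-1}}^2+\int\Big(\frac12(c^2+W+2\Theta)d^2+\frac13d^3\Big)dx.$$
Since $d\in L^\infty H^2$ and $\partial_td\in L^\infty(H^1\cap\dot H^{-1})$, we may differentiate to get
$$\mathcal E'=\frac12\int\partial_t(W+2\Theta)\,d^2\,dx-\langle\mathcal P,\partial_td\rangle_{\dot H^{-1}}.$$

We have $c^2+W>1$ and $\Theta=O(\lambda^{-1})$. As long as $\|d\|_{L^\infty}\le\frac12$, it follows that
$$\mathcal E\ge\tfrac14\big(\|d\|_{L^2}^2+\|\partial_td\|^2_{\dot H^{-1}}\big).$$
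Grönwall's inequality, (8.10), (8.13) and Lemma 8.2 then give
$$\|d(t)\|_{L^2}\le C_1(\eta+o(1))\,\mathfrak n.\tag{8.14}$$
The constant $C_1$ depends only on $c$, $C_\beta$ and $A$. In particular it does not depend on $\eta$, $v^\sharp$ or $\kappa$.

The norm $\|d\|_{H^2}$ is bounded uniformly in $\lambda$. So (8.14) implies
$$\|d\|_{L^\infty}\lesssim\|d\|_{L^2}^{1/4}\|d\|_{H^2}^{3/4}=o(1).$$
By continuity, (8.14) holds on all of $[0,t_1]$.

We take $\eta=\eta_0/(C_1+2)$ in Section 8.1. Since $t_1/\tau$ is an integer, $\Theta(t_1)=c\lambda^{-1}v^\sharp(t_1,Y,X)$. Write $\theta(t_1)=c\lambda^{-1}f(Y,X)$. By (8.4), (8.12) and (8.14), we have $\|f-v(t_1)\|_{L^2}\le\eta_0$ for large $\lambda$. Then (8.3) and (8.12) give
$$\|\phi(t_1)\|_{H^s}\ge\||D_1|^{s-1}\theta(t_1)\|_{L^2}=cb\,[f]>1/\delta.$$
This contradiction proves Theorem 1.2. ∎
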